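\documentclass[12pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\bn}{\mathbf n}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

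\begin{document}

\title{Pisot morphic sequences along Piatetski-Shapiro sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study morphic sequences $a(n)$ that come from substitutions whose word lengths obey the recurrence of a Pisot number. For every non-integer $c>1$ we prove that $a(\lfloor n^c\rfloor)$ inherits the letter frequencies of $a(n)$ and is orthogonal to the M\"obius function. No synchronization is assumed. For the sum of digits in Pisot numeration systems we obtain a power saving, both along $\lfloor n^c\rfloor$ and along $\lfloor p^c\rfloor$ with $p$ prime. When the Pisot number is a unit, the method also applies to polynomials of every degree. This proves a conjecture of Drmota, M\"ullner and Rivat for these systems, which include the Zeckendorf and Tribonacci expansions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be a non-erasing substitution on a finite alphabet $\mathcal A$, with a fixed point $u_0u_1u_2\cdots$. A complex sequence $a(n)$ is \emph{morphic} if, for some such fixed point, $a(n)$ is a function of the letter $u_n$. Recall that a Pisot number is an algebraic integer $\beta>1$ whose other conjugates lie in the open unit disc. We include the integers $\beta\ge2$.

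We say that $\sigma$ has \emph{Pisot growth} if there is a Pisot number $\beta$ with the following property: for each letter $\alpha$, the lengths $|\sigma^j(\alpha)|$ satisfy, for all large $j$, the linear recurrence given by the minimal polynomial of $\beta$. The sequence $a(n)$ is then called \emph{Pisot morphic}. The condition concerns lengths only, so the incidence matrix may have other large eigenvalues. The class contains the fixed points of irreducible Pisot substitutions and all automatic sequences. It also contains every sequence computed by a finite automaton from the Zeckendorf or the Tribonacci expansion of $n$.

One expects that such sequences keep their letter frequencies along $\floor{n^c}$ for all non-integer $c>1$. For automatic sequences and $c<7/5$ this is a theorem of Deshouillers, Drmota and Morgenbesser \cite{DDM}, who built on work of Mauduit and Rivat \cite{MR05}. Spiegelhofer reached $c<2$ for the Thue--Morse sequence \cite{Sp20} and $c<4/3$ for the Zeckendorf sum of digits \cite{Sp14}. M\"obius orthogonality in the Thue--Morse case was studied by Shubin \cite{Shu}.

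The full range of $c$ was treated by Deshouillers, Drmota, M\"ullner, Shubin and Spiegelhofer \cite{DDMSS} for synchronizing automatic sequences, and they expected that synchronization is not needed for the frequencies. Konieczny and M\"ullner \cite{KM} obtained results for all $c$ on bracket words, such as the Fibonacci word. In these cases a value is essentially determined by boundedly many fractional parts. In general $a(\floor{n^c})$ depends on all digits of $\floor{n^c}$, and there are $c$ times as many of these as $n$ has digits.

Our main result covers all exponents and all Pisot morphic sequences.

\begin{theorem}\label{Th1}
Let $a(n)$ be Pisot morphic and let $c>1$ be a non-integer. Then
\[
\sum_{n\le x}a(\floor{n^c})=\int_0^x a(\floor{t^c})\,dt+o(x).
\]
In particular, a value that has an asymptotic frequency in $a(n)$ has the same frequency in $a(\floor{n^c})$.
\end{theorem}

If $\sigma$ is primitive, the proof shows that every point of its subshift is equidistributed along the times $\floor{n^c}$.

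We can treat polynomials at the same time. Call a function $g$ \emph{admissible} in each of the following two cases.
\begin{itemize}
\item[(A)] $g(x)=x^c$, where $c>1$ is not an integer.
\item[(B)] $g\in\Z[x]$ has degree $c\ge1$, $g(\N)\subseteq\N$, and $\beta$ is an algebraic unit.
\end{itemize}

\begin{theorem}\label{Th2}
Let $a(n)$ be Pisot morphic and let $g$ be admissible. Then
\[
\sum_{n\le x}\mu(n)\,a(\floor{g(n)})=o(x).
\]
If $\sigma$ is primitive, then $a(\floor{g(n)})$ has letter frequencies in case \textup{(B)} as well.
\end{theorem}

For digit sums we obtain a power saving, and we can pass to primes. Let $b_1,\dots,b_k\ge0$ be integers with $b_k\ge1$ and $B=b_1+\dots+b_k\ge2$. Assume that $(b_i,\dots,b_k)\le(b_1,\dots,b_{k-i+1})$ lexicographically for $1<i\le k$. Put
\[
G_j=1+\sum_{i=1}^{j}b_iG_{j-i}\quad(0\le j<k),\qquad G_j=\sum_{i=1}^kb_iG_{j-i}\quad(j\ge k).
\]
Let $s_G(n)$ be the sum of the digits in the greedy expansion of $n$ with respect to $(G_j)$. We call $G$ a \emph{Pisot system} if $X^k-b_1X^{k-1}-\dots-b_k$ is the minimal polynomial of a Pisot number $\beta$. This number is a unit exactly when $b_k=1$.

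\begin{theorem}\label{Th3}
Let $G$ be a Pisot system, let $g$ be admissible, and let $m\ge2$ be coprime to $B-1$. There is $\delta>0$ such that, for every integer $r$,
\begin{align*}
\#\{n\le x: s_G(\floor{g(n)})\equiv r\bmod m\}&=\frac xm+O(x^{1-\delta}),\\
\#\{p\le x \text{ prime}: s_G(\floor{g(p)})\equiv r\bmod m\}&=\frac{\pi(x)}m+O(x^{1-\delta}).
\end{align*}
\end{theorem}

Drmota, M\"ullner and Rivat \cite[Conjecture~1.1]{DMR} extended Gelfond's problem on polynomial values to the systems $G$. They proved equidistribution of $s_G(P(n))$ when $b_1$ is large in terms of $\deg P$, and they note that otherwise even squares and cubes seem difficult. An integer-valued polynomial has integer coefficients on each residue class modulo $(\deg P)!$. So Theorem~\ref{Th3} proves their conjecture for all Pisot systems with $b_k=1$. We record the two best known cases.

\begin{corollary}
Let $P$ be a non-constant polynomial with $P(\N)\subseteq\N$. The Zeckendorf sum of digits of $P(n)$ is uniformly distributed modulo every $m$. The Tribonacci sum of digits of $P(n)$ is uniformly distributed modulo every odd $m$.
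\end{corollary}

For the Zeckendorf expansion and $g(x)=x$, the second formula of Theorem~\ref{Th3} is due to Drmota, M\"ullner and Spiegelhofer \cite{DMS}. According to \cite{DMR}, the case $g(x)=x$ for other $G$ is the subject of ongoing work by Jelinek, Spiegelhofer and Thuswaldner.

We do not treat substitutions without Pisot growth, nor polynomials when $\beta$ is not a unit. For general Pisot morphic sequences we obtain neither an error term nor a prime number theorem.

\subsection{Plan of the paper}
All three theorems rest on Proposition~\ref{main}, which bounds sums along $\floor{g(n)}$ by a uniformity norm of the original sequence. We deduce Theorems~\ref{Th1} and~\ref{Th2} from it in Section~\ref{s2}, and Theorem~\ref{Th3} in Section~\ref{s3}. The proposition is proved in Section~\ref{s4}.

The idea of cutting off digits by differencing is due to Mauduit and Rivat \cite{MR09}. Spiegelhofer \cite{Sp20,Sp23} iterated it until only a Gowers norm remains, and this was carried over to the Zeckendorf expansion in \cite{DMS}. In that method each block of digits is removed by a shift of $n$ that leaves the block unchanged. For a nonlinear function, the product of this shift with all the other shifts must leave the block unchanged too. For large $c$ these conditions are too numerous.

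Our new ingredient is Proposition~\ref{scheme}. It provides integers $Q_1,\dots,Q_J$ such that all the conditions on the shifts $yQ_1,\dots,yQ_J$ follow from conditions on $y$ that involve an arbitrarily small proportion of the digits.

\subsection{Notation and standard results}
We write $\e(x)=\exp(2\pi ix)$ and $[H]=\{1,\dots,H\}$. The symbol $\norm x$ is the distance from $x$ to $\Z$, $\E$ denotes an average, and $n\sim N$ means $N<n\le2N$. The degree of $\beta$ is $k$. We use the following known facts.

\smallskip
(S1) \emph{Van der Corput's derivative test} \cite[Chapter~8]{IK}. Let $N^{1/2}\le D\le N^C$, and suppose that $|F^{(j)}|\asymp DN^{-j}$ on $[N,2N]$ for $2\le j\le C+2$. Then $\E_{n\sim N}\e(F(n))\ll N^{-\alpha}$, where $\alpha=\alpha(C)>0$.

\smallskip
(S2) Let $\gamma\notin\Z$ and $0<D=|\theta|N^\gamma\le N^C$. The proportion of $n\sim N$ with $\norm{\theta n^\gamma}\le\rho\min(1,D)$ is $O(\rho+N^{-\alpha})$, for some $\alpha=\alpha(C)>0$. For $D\le N^{1/2}$ this holds because $\theta n^\gamma$ is monotone with derivative of size $D/N$. Otherwise it follows from (S1) and the Erd\H os--Tur\'an inequality.

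\smallskip
(S3) \emph{Weyl's and Vinogradov's lemmas} \cite[Proposition~4.3 and Lemma~4.5]{GT}. Let $P(n)=\sum_{t\le d}\theta_tn^t$ and $0<\rho<1/2$. Let $n$ range over $[1,N]$ or $(N,2N]$, where $N$ exceeds a large power of $1/\rho$. If $|\E_n\e(P(n))|\ge\rho$, then some $1\le q\le\rho^{-O_d(1)}$ satisfies $\norm{q\theta_t}\le\rho^{-O_d(1)}N^{-t}$ for $1\le t\le d$. If $\norm{P(n)}\le\gamma\le\rho/4$ for a proportion at least $\rho$ of the $n$, then some $1\le q\le\rho^{-O_d(1)}$ satisfies $\norm{q\theta_d}\le\gamma\rho^{-O_d(1)}N^{-d}$.

\smallskip
(S4) Let $R\ge2$. A function on $\T^D$ that is bounded by $1$ and has Lipschitz constant at most $R$ is uniformly within $1/R$ of a trigonometric polynomial whose degree and weight are at most $R^{O_D(1)}$. The \emph{weight} is the sum of the moduli of the coefficients.

\smallskip
(S5) \emph{The box inequality}, which is $J$ applications of Cauchy--Schwarz (cf.\ \cite{BNS}). Let $r=(r_1,\dots,r_J)$ range over a product of finite sets. A \emph{cylinder product} is a function $W_1(r)\cdots W_J(r)$, where $|W_j|\le1$ and $W_j$ does not depend on $r_j$. For every cylinder product $W$ and every $F$,
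\[
\bigl|\E_rF(r)W(r)\bigr|^{2^J}\le\norm F_\square^{2^J}:=\E_{r^0,r^1}\prod_{\omega\in\{0,1\}^J}\mathcal C^{|\omega|}F(r^\omega).
\]
Here $r^\omega=(r_1^{\omega_1},\dots,r_J^{\omega_J})$, and $\mathcal C$ is complex conjugation.

\section{Proof of Theorems~\ref{Th1} and~\ref{Th2}}\label{s2}

\subsection{The main estimate}
Suppose first that $\sigma$ is primitive. Powers of $\sigma$ again have Pisot growth. So we may assume that the subshift of $\sigma$ contains a two-sided fixed point $\bu=(u_n)_{n\in\Z}$. Every finite piece of the original fixed point occurs in $\bu$.

A sequence $f\colon\Z\to\C$ is \emph{$H$-local} if $f(n)$ is a function of $u_{n-H}\cdots u_{n+H}$. It is \emph{local} if this holds for some $H$. For $K\ge2$ put
\[
\U_K(f;H)=\sup_{n_0,W}\bigl|\E_{h\in[H]^K}f(n_0+h_1+\dots+h_K)W(h)\bigr|,
\]
where $n_0\in\Z$ and $W$ is a cylinder product.

\begin{proposition}\label{main}
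Let $g$ be admissible and $0<\varepsilon\le1/2$. There are $K\ge2$ and $\delta>0$ with the following property. Let $1\le H\le x^\delta$, let $f$ be $H$-local with $|f|\le1$, and let $n_0\in\Z$. Put
\[
\phi(n)=f(n_0+\floor{g(n)}),\qquad \Delta=\bigl(\U_K(f;H)+1/H\bigr)^\delta .
\]
\begin{itemize}
\item[(I)] Let $m\le x^\delta$ and $N=x/m$. Then $\sum_{n\in I}\phi(mn)\ll N\Delta$ for all intervals $I\subseteq(N,2N]$.
\item[(II)] Let $x^\varepsilon\le M\le x^{1/2}$ and $N=x/M$. Then all but $O(M^2x^{-\delta})$ pairs $m_1,m_2\sim M$ satisfy $\sum_{n\in I}\phi(m_1n)\overline{\phi(m_2n)}\ll N\Delta$ for all intervals $I\subseteq(N,2N]$.
\end{itemize}
The numbers $K$, $\delta$ and the implied constants depend only on $\sigma$, $g$ and $\varepsilon$.
\end{proposition}

We combine this with a decomposition that comes from ergodic theory.

\begin{lemma}\label{decomp}
Let $a\colon\Z\to[-1,1]$ be local, $K\ge2$ and $0<\eta<1$. There are a finite sum $b(n)=\sum_ic_i\e(\theta_in)$ with the same mean value as $a$, and a local sequence $f$ with $|f|\le1$, such that
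\[
\sup_n|a(n)-b(n)-3f(n)|\le\eta,\qquad \limsup_{H\to\infty}\U_K(f;H)\le\eta.
\]
\end{lemma}

\begin{proof}
The subshift $(X,S)$ of $\sigma$ is minimal and uniquely ergodic, and its eigenfunctions are continuous \cite{Host,Q}. We regard local sequences as locally constant functions on $X$.

Let $\hk\cdot_K$ be the Host--Kra seminorm \cite{HK}. It is bounded by the $L^{2^K}$ norm, and it vanishes on bounded functions orthogonal to all nilsystem factors. By Host, Kra and Maass \cite{HKM}, every nilsystem factor of a substitution system is a rotation. So if $a'$ is the projection of $a$ to the Kronecker factor, then $\hk{a-a'}_K=0$.

Convolving $a'$ with a non-negative trigonometric kernel gives a finite sum $b$ of eigenfunctions. It satisfies $|b|\le1$, has the same mean as $a$, and can be made arbitrarily close to $a'$ in $L^{2^K}$. Since $b$ is continuous, we can approximate $(a-b)/3$ uniformly by a real local function $f$, and $\hk f_K$ is then as small as we wish.

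It remains to show that $\limsup_H\U_K(f;H)\le\hk f_K$. In the definition of $\U_K$, replace $h$ by $h+r$ and average over $r\in[H_0]^K$. This costs $O(H_0/H)$. Now apply (S5) in $r$, H\"older's inequality in $h$, and unique ergodicity. We obtain
\[
\limsup_{H\to\infty}\U_K(f;H)^{2^K}\le\E_{r^0,r^1\in[H_0]^K}\int_X\prod_\omega f\circ S^{r_1^{\omega_1}+\dots+r_K^{\omega_K}}.
\]
By the convergence of averages along cubes \cite{HK}, the right side tends to $\hk f_K^{2^K}$ as $H_0\to\infty$.
\end{proof}

\subsection{Primitive substitutions}
We prove the assertions for $a(n_0+\floor{g(n)})$, uniformly in $n_0\in\Z$. We may assume that $a$ takes values in $[-1,1]$.

For $a(n)=\e(\theta n)$ the required facts are classical. In case (A), $\e(\theta\floor{n^c})$ has mean value $0$ unless $\theta\in\Z$. In case (B), $\e(\theta g(n))$ has a mean value by Weyl's theorem. Moreover $\sum_{n\le x}\mu(n)\e(\theta\floor{g(n)})=o(x)$. In case (B) this is the theorem of Davenport and Hua. In case (A), approximating $\e(-\theta\{t\})$ by trigonometric polynomials reduces it to $\sum_{n\le x}\mu(n)\e(\theta'n^c)=o(x)$. That estimate follows from K\'atai's criterion \cite{Katai} if $\theta'\ne0$, and from the prime number theorem if $\theta'=0$.

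Let $f$ be as in Lemma~\ref{decomp}, and fix a large $H$. Part (I) of Proposition~\ref{main}, with $m=1$, gives $\sum_{n\le x}\phi(n)\ll\eta^\delta x$ for large $x$. Letting $\eta\to0$ shows that $a(n_0+\floor{g(n)})$ has a mean value. In case (A) this is the mean value $\bar a$ of $a$, uniformly in $n_0$. Unique ergodicity and partial summation also give
\[
\int_0^xa(n_0+\floor{t^c})\,dt=\bar ax+o(x),
\]
again uniformly in $n_0$.

For the M\"obius function we follow K\'atai's argument. Fix a small $\varepsilon>0$. Let $\mathcal P$ be the set of primes in $[x^{2\varepsilon},x^{1/4}]$, and put $\mathcal L=\sum_{p\in\mathcal P}1/p$. The Tur\'an--Kubilius inequality gives
\[
\sum_{n\le x}\mu(n)\phi(n)=-\frac1{\mathcal L}\sum_{p\in\mathcal P}\sum_{n\le x/p}\mu(n)\phi(pn)+O(x\mathcal L^{-1/2}).
\]
Split the double sum into ranges $p\sim M$, $n\sim N$, and discard those with $MN\le x^{3/4}$. By Cauchy--Schwarz in $n$ and part (II), each remaining range contributes
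\[
\ll_\varepsilon MN\bigl(\Delta^{1/2}/\log M+x^{-\delta/3}\bigr).
\]
Therefore
\[
\limsup_{x\to\infty}\ \sup_{n_0}\frac1x\Bigl|\sum_{n\le x}\mu(n)a(n_0+\floor{g(n)})\Bigr|\le O\bigl((\log1/\varepsilon)^{-1/2}\bigr)+O_\varepsilon(\eta^{\delta/2}).
\]
We let $\eta\to0$ and then $\varepsilon\to0$.

\subsection{General substitutions}
Draw an edge from $\alpha$ to $\alpha'$ if $\alpha'$ occurs in $\sigma(\alpha)$. Call a letter \emph{terminal} if no edge leaves its strongly connected component. After replacing $\sigma$ by a power, its restriction to each terminal component is primitive.

Every word $\sigma^{|\mathcal A|}(\alpha)$ contains a terminal letter, and $|\sigma^j(\alpha)|\asymp\beta^j$ for all letters. Cut $\sigma^j(\alpha)$ into words $\sigma^{j-i}(\alpha')$. It follows that the proportion of its length covered by non-terminal $\alpha'$ tends to $0$ as $i\to\infty$, uniformly in $j\ge i$.

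Given $\eta>0$, we can therefore cover $[0,g(x)]$ by $O_\eta(1)$ blocks $\sigma^j(\alpha)$ of the fixed point, such that the non-terminal blocks have total length at most $\eta g(x)$. These blocks contribute $O(\eta^{1/c}x)+O_\eta(1)$ to the sums and to the integral. On a terminal block, $a$ agrees with a translate of a sequence generated by a primitive substitution. The estimates above apply there because they are uniform in $n_0$. This proves the two asymptotic formulas. The last sentence of Theorem~\ref{Th1} follows by partial summation. \qed

\section{Proof of Theorem~\ref{Th3}}\label{s3}

The sequence $s_G(n)\bmod m$ is the second component of the fixed point, starting with $(1,0)$, of the substitution
\[
(i,r)\mapsto(1,r)(1,r+1)\cdots(1,r+b_i-1)(i+1,r+b_i)
\]
on $[k]\times\Z/m\Z$. The last letter is omitted when $i=k$. This substitution is primitive and has Pisot growth.

Let $\theta\in\frac1m\Z\setminus\Z$ and $f(n)=\e(\theta s_G(n))$. Then $(B-1)\theta\notin\Z$. The next lemma is a variant of the Gowers norm estimates in \cite{DMS,Jel}. We include a short proof.

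\begin{lemma}\label{digits}
For every $K\ge2$ there is $\eta>0$ such that $\U_K(f;H)\ll H^{-\eta}$.
\end{lemma}

\begin{proof}
A digit string, continued by zeros, is a greedy expansion exactly when each of its factors of length $k$ is lexicographically smaller than $b_1\cdots b_k$ (see \cite{DMR}). The number $G_{i+k}-G_i$ has the digits $b_1\cdots b_{k-1}(b_k-1)$, ending at position $i$. For $\epsilon\in\{0,1\}^K$ consider
\begin{equation}\label{gadget}
G_i+\sum_{j=1}^K\epsilon_j\bigl(G_{i+jk}-G_{i+(j-1)k}\bigr).
\end{equation}
If $\epsilon$ begins with exactly $l$ ones, the first $l+1$ terms add up to $G_{i+lk}$. Together with the digits of the other terms, this gives the greedy expansion. So the digit sum of \eqref{gadget} is
\[
Z(\epsilon)=1+(B-1)\sum_{j=1}^K(\epsilon_j-\epsilon_1\cdots\epsilon_j).
\]
The coefficient of $\epsilon_1\cdots\epsilon_K$ is $1-B$. Hence $\varrho:=\norm{\e(\theta Z)}_\square<1$.

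Put $L=(K+2)k+1$, and let $R$ be maximal with $G_{RL}\le H$. Divide the lowest $RL$ positions into $R$ blocks. A block of an integer is \emph{special} if it consists of one of the $2^K$ patterns \eqref{gadget}, with $k$ zeros on each side. Replacing any block of a greedy expansion by a special one gives a greedy expansion.

Call two integers equivalent if their special blocks are in the same places and all their other digits agree. A class with $l$ special blocks has the form $\{n_1+y_1+\dots+y_K\}$. Here $0\le y_j\le H$, and $y_j$ depends only on the $l$ variables $\epsilon_j$ belonging to these blocks. The box norm of $f$ on this product set is $\varrho^l$.

In the definition of $\U_K$ we may take $n_0\ge0$. Since $K\ge2$, the extension of $W$ by zero is a cylinder product on $\Z^K$. The average in question equals $H^{-1}\sum_nf(n)D(n)$, where
\[
D(n)=H^{1-K}\sum_{n_0+h_1+\dots+h_K=n}W(h).
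\]
Substituting $h_j+y_j$ for $h_j$ shows that $D(n_1+y_1+\dots+y_K)$ is $H^{1-K}$ times a sum of $O(H^{K-1})$ cylinder products in $y$. By (S5), the mean of $fD$ over the class is $O(\varrho^l)$.

The integers with prescribed digits above the $R$ blocks form an interval of length at most $H$. Conditionally on all other digits, a block is special with probability at least $(b_1+1)^{-L}$. So the mean of $\varrho^l$ over such an interval is at most
\[
\bigl(1-(1-\varrho)(b_1+1)^{-L}\bigr)^R\ll H^{-\eta}.
\]
As $D$ is supported on an interval of length $KH$, the lemma follows.
\end{proof}

With $H=\floor{x^\delta}$, both parts of Proposition~\ref{main} now save a power of $x$ for $\phi(n)=\e(\theta s_G(\floor{g(n)}))$. Part (I) and summation over $\theta$ give the first formula of Theorem~\ref{Th3}.

For the second, let $\delta$ be the exponent of Proposition~\ref{main} for $\varepsilon=1/2$. Apply Vaughan's identity \cite[Chapter~13]{IK} to $\sum_{n\le x}\Lambda(n)\phi(n)$, with both parameters equal to $x^{\delta/3}$. Split the sums into dyadic ranges, and estimate those with $MN\le x^{3/4}$ trivially.

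In the sums of type I the outer variable is at most $x^{2\delta/3}$, so part (I) and partial summation apply. In the sums of type II both variables exceed $x^{\delta/3}$. There we use Cauchy--Schwarz in the longer variable, and then part (II) with $\varepsilon=\delta/4$. The coefficients are $x^{o(1)}$, so $\sum_{n\le x}\Lambda(n)\phi(n)\ll x^{1-\delta'}$ for some $\delta'>0$. Partial summation and summation over $\theta$ finish the proof. \qed

\section{Proof of Proposition~\ref{main}}\label{s4}

Put $\bb=(1,\beta,\dots,\beta^{k-1})$. For real $\tau$ and integers $\lambda\ge0$ let
\[
\pi_\lambda(\tau)=\beta^{-\lambda}\tau\bb\bmod\Z^k\in\T^k,\qquad \norm\tau_*=\max_{0\le i<k}\norm{\beta^i\tau}.
\]
For integers $q$ and $u\ge0$ we have $\norm{q\tau}_*\le|q|\norm\tau_*$ and $\norm{\beta^u\tau}_*\ll\beta^u\norm\tau_*$. One should think of $\pi_\lambda(\tau)$ as the digits of $\tau$ near position $\lambda$.

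\subsection{Construction of the multipliers}

\begin{definition}
Let $d\ge0$ and $\kappa>0$. A \emph{$(d,\kappa)$-scheme} consists of constants $J\ge1$, $R\ge0$, $\eta>0$ and $\epsilon_1,\dots,\epsilon_R>0$ with $\sum_l\epsilon_l\le\kappa$, together with the following data for each large integer $v$, where $V=\beta^v$:
\begin{itemize}
\item positive integers $Q_1,\dots,Q_J\le V^\kappa$, called the \emph{multipliers};
\item numbers $\gamma_1,\dots,\gamma_R$ of the form $q\beta^u$, with integers $1\le q\le V^\kappa$ and $0\le u<v$;
\item a map $u\mapsto j(u)$ from $\{0,\dots,v-1\}$ to $[J]$.
\end{itemize}
We require that every real $A$ satisfying the \emph{conditions}
\begin{equation}\label{cond}
\norm{\gamma_lA}_*\le V^{-\epsilon_l}\qquad(1\le l\le R)
\end{equation}
also satisfies
\begin{equation}\label{concl}
\norm{\beta^uQA}_*\le V^{-\eta}
\end{equation}
whenever $0\le u<v$ and $Q$ is a product of at most $d$ multipliers, one of which is $Q_{j(u)}$. Repeated factors are allowed. In a \emph{diagonal} $(d,\kappa)$-scheme, \eqref{concl} is required only for $Q=Q_{j(u)}^d$.
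\end{definition}

\begin{proposition}\label{scheme}
A $(d,\kappa)$-scheme exists for all $d\ge0$ and $\kappa>0$.
\end{proposition}

We begin with a single linear relation.

\begin{lemma}\label{relation}
Let $d\ge1$. There are $S\ge2$ and $C$ such that, for every integer $w\ge1$,
\[
\sum_{0\le i<S}c_ix_i^d\beta^{iw}=0
\]
for some positive integers $x_i\le\beta^{Cw}$ and some $c_i\in\{0,\pm1\}$, not all zero.
\end{lemma}

\begin{proof}
We use a theorem of Schmidt \cite{Sch}. There is $s=s(d)\ge2$ such that, for all integers $a_1,\dots,a_s$, the equation $\sum\pm a_ix_i^d=0$ is solvable with some choice of signs and with integers $0\le x_i\le\max(1,|a_1|,\dots,|a_s|)$, not all zero.

Take $S=s^k$, and write the numbers $\beta^{iw}$ in the basis $1,\beta,\dots,\beta^{k-1}$. Divide them into groups of $s$, and apply Schmidt's theorem to the first coordinates in each group. This gives $s^{k-1}$ non-trivial combinations with disjoint supports and first coordinate zero. Treat these in the same way using the second coordinate, and so on. After $k$ steps we have a non-trivial vanishing combination whose coefficients are $\pm$ $d$-th powers of size $\beta^{O(w)}$. Where a coefficient is zero we put $c_i=0$ and $x_i=1$.
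\end{proof}

The tensor power trick turns this small saving into a large one.

\begin{lemma}\label{diagonal}
A diagonal $(d,\kappa)$-scheme exists for all $d\ge1$ and $\kappa>0$.
\end{lemma}

\begin{proof}
Choose $n$ with $4(1-1/S)^n\le\kappa$, and then a large integer $D$. Put $\eta=1/(DS^n)$, $w=\floor{\eta v}$ and $T=\beta^w$. For $0\le l<n$, apply Lemma~\ref{relation} with $S^lw$ in place of $w$. It gives integers $x_{l,i}$ such that one of the $S$ numbers $x_{l,i}^dT^{iS^l}$ is a combination of the others, with coefficients $0,\pm1$.

For $i=\sum_{l<n}i_lS^l$ with $0\le i_l<S$, put $Q_i=\prod_lx_{l,i_l}$. Then $Q_i\le T^{CS^n}\le V^\kappa$ if $D$ is large, and
\[
Q_i^dT^i=\prod_{l<n}x_{l,i_l}^dT^{i_lS^l}.
\]
So there is a set $\mathcal I$ of $(S-1)^n$ indices such that each of the $S^n$ numbers $Q_i^dT^i$ is a combination, with coefficients $0,\pm1$, of those with $i\in\mathcal I$. We impose the conditions
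\[
\norm{Q_i^dT^{bS^n+i}A}_*\le V^{-4\eta}\qquad(0\le b<D,\ i\in\mathcal I).
\]
Their exponents add up to $4(1-1/S)^n\le\kappa$. They imply the bound $O(V^{-4\eta})$ for all $b<D$ and all $i<S^n$.

For large $v$, each $u<v$ can be written as $(bS^n+i)w+u'$ with $b<D$, $i<S^n$ and $0\le u'<2w$. Then $\norm{\beta^uQ_i^dA}_*\ll T^2V^{-4\eta}\le V^{-2\eta}$, and we assign the multiplier $Q_i$ to $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{scheme}]
We use induction on $d$. For $d=0$ take $J=1$, $Q_1=1$, $R=0$ and $\eta=1$.

Let $d\ge1$ and $\kappa_0=\kappa/(2d+1)$. Let $\mathcal S_0$ be a diagonal $(d,\kappa_0)$-scheme, with multipliers $P_1,\dots,P_L$, map $u\mapsto l(u)$ and exponent $\eta_0$. For $l=1,\dots,L$ in turn we choose a $(d-1,\kappa_l)$-scheme $\mathcal S_l$, with multipliers $Q_{l,j}$, map $j_l$ and exponent $\eta_l$. To specify $\kappa_l$, let $\mathcal M_l$ be the indexed family of all products of at most $2d$ multipliers of $\mathcal S_0,\dots,\mathcal S_{l-1}$. Its size does not depend on $v$. We take
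\[
\kappa_l=\min\Bigl(\kappa_0,\ \frac\kappa{2L|\mathcal M_l|},\ \frac{\eta_0}{2d},\dots,\frac{\eta_{l-1}}{2d}\Bigr).
\]

The new multipliers are the numbers $P_lQ_{l,j}$, and we call $l$ the \emph{colour} of such a multiplier. To $u$ we assign $P_lQ_{l,j_l(u)}$ with $l=l(u)$. The new conditions are those of $\mathcal S_0$ for $A$, together with those of $\mathcal S_l$ for $MA$, for all $l$ and all $M\in\mathcal M_l$. Their exponents add up to at most $\kappa_0+\kappa/2\le\kappa$. All the integers involved are at most $V^{(2d+1)\kappa_0}=V^\kappa$.

Let $Q$ be a product of at most $d$ new multipliers, including the one assigned to $u$, and let $l=l(u)$. Suppose first that $Q$ has $d$ factors of colour $l$. Then $Q$ is $P_l^d$ times an integer that is at most $V^{d\kappa_l}\le V^{\eta_0/2}$. So $\mathcal S_0$ gives $\norm{\beta^uQA}_*\le V^{-\eta_0/2}$.

Otherwise the number of factors of colour $l$ lies between $1$ and $d-1$. We can then write $Q=MQ'Q''$, where
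\begin{itemize}
\item $M\in\mathcal M_l$;
\item $Q'$ is a product of at most $d-1$ multipliers of $\mathcal S_l$, including $Q_{l,j_l(u)}$;
\item $Q''$ is a product of at most $d$ multipliers of later schemes, so that $Q''\le V^{\eta_l/2}$.
\end{itemize}
The scheme $\mathcal S_l$, applied to $MA$, gives $\norm{\beta^uQA}_*\le V^{-\eta_l/2}$. Thus \eqref{concl} holds with $\eta=\frac12\min_{0\le l\le L}\eta_l$.
\end{proof}

\subsection{A product formula}
We next write $f$ as a bounded sum of products of functions on tori. Detecting digits on a torus is a familiar device in the Pisot setting, see \cite{DS,DMS}. The version below has no exceptional set.

For $\bx\in\R^k$, let $(L_\lambda(\bx))_{\lambda\ge0}$ be the solution of the recurrence of $\beta$ with initial values $\bx$. Then $L_\lambda(\bb)=\beta^\lambda$. There are a decomposition $\R^k=\R\bb\oplus\mathcal W$ and a number $0<\vartheta<1$ such that $|L_\lambda(\bx)|\ll\vartheta^\lambda|\bx|$ on $\mathcal W$. We write $\bx^\circ$ for the component of $\bx$ in $\mathcal W$. An integer solution that tends to zero vanishes identically, so $\mathcal W\cap\Z^k=\{0\}$.

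Suppose that the recurrence for the lengths holds from the index $\lambda_*$ on. Cutting $\bu=\sigma^{\lambda_*+\lambda}(\bu)$ into the images of single letters divides $\R$ into labelled intervals of length $\asymp\beta^\lambda$. We call them the \emph{tiles of level $\lambda$}.

For a word $w$ put $\mathbf l(w)=(|\sigma^{\lambda_*+i}(w)|)_{0\le i<k}$. Every factor $w$ of $\bu$ is a concatenation of words $\sigma^j(\alpha)$ in which each $j$ occurs $O(1)$ times. Also $\mathbf l(\sigma^j(\alpha))^\circ=O(\vartheta^j)$. Hence $\mathbf l(w)^\circ=O(1)$. So there is $C_0>0$ such that every endpoint of a tile of level $\lambda$ has the form
\begin{equation}\label{endpoint}
L_\lambda(\bn),\qquad \bn\in\Z^k,\quad|\bn^\circ|\le C_0 .
\end{equation}

Fix a small $c_0>0$. A \emph{chart} is a pair $s=(w,i)$. Here $w$ is a factor of $\bu$ of a fixed large odd length, and $i\ge0$ is an integer below a fixed bound. Each occurrence of $w$ in $\bu$ gives a patch of tiles of level $\lambda$. Let $P$ be the left endpoint of its middle tile, and let $\Omega_{\lambda,s}$ be the union, over all occurrences, of the intervals
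\[
P+c_0\beta^\lambda(i-1,i+1).
\]
We choose the bound on $i$ so that every interval of length $c_0\beta^\lambda/2$ lies in some $\Omega_{\lambda,s}$. We then choose the length of $w$ so that each patch covers the $\beta^\lambda$-neighbourhood of its interval.

A function $F$ on $\R$ is \emph{determined at level $\lambda$} if $F(\tau)$ depends only on the labels and positions, relative to $\tau$, of the tiles of level $\lambda$ that meet $[\tau-\beta^\lambda,\tau+\beta^\lambda]$.

\begin{lemma}\label{torus}
Let $\lambda$ be large, let $s$ be a chart, and let $F$ be a Lipschitz function determined at level $\lambda$, with $|F|\le1$. There is a function $F_{\lambda,s}$ on $\T^k$, with $|F_{\lambda,s}|\le1$ and $\Lip F_{\lambda,s}\ll1+\beta^\lambda\Lip F$, that has the following properties.
\begin{itemize}
\item[(a)] $F(\tau)=F_{\lambda,s}(\pi_\lambda(\tau))$ for $\tau\in\Omega_{\lambda,s}$.
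\item[(b)] For each real $\tau$ there are $\theta\in[0,1]$ and $\tilde\tau\in\R$ such that
\[
F_{\lambda,s}(\pi_\lambda(\tau+h))=\theta F(\tilde\tau+h)+O(|h|\beta^{-\lambda})\qquad(h\in\R),
\]
and $\norm{\beta^{-\lambda'}(\tilde\tau-\tau)}_*\ll\vartheta^{\lambda-\lambda'}$ for $0\le\lambda'\le\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s=(w,i)$, and let $L_\lambda(\bn_s)$ be one of the points $P$, written as in \eqref{endpoint}. Let $\psi\colon\R\to[0,1]$ be Lipschitz, equal to $1$ on $[-1,1]$ and equal to $0$ outside $[-2,2]$. Put
\[
\rho(\bx)=\psi\Bigl(\frac{|\bx^\circ|}{C_0}\Bigr)\psi\Bigl(\frac{L_\lambda(\bx)}{c_0\beta^\lambda}-i\Bigr),\qquad
F_{\lambda,s}(\bx)=\sum_{\bn\in\Z^k}\rho(\bx-\bn)F\bigl(L_\lambda(\bx-\bn+\bn_s)\bigr).
\]
The difference of two points in the support of $\rho$ is bounded and lies within $O(c_0+\vartheta^\lambda)$ of $\mathcal W$. For small $c_0$ and large $\lambda$ it is therefore not a non-zero integer vector. So at most one weight $\rho(\bx-\bn)$ is non-zero, which gives the two bounds.

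At $\bx=\beta^{-\lambda}\tau\bb$ the sum equals
\[
\sum_{\bn}\psi\Bigl(\frac{|\bn^\circ|}{C_0}\Bigr)\psi\Bigl(\frac{\tau-L_\lambda(\bn)}{c_0\beta^\lambda}-i\Bigr)F\bigl(\tau+L_\lambda(\bn_s-\bn)\bigr).
\]
If $\tau\in\Omega_{\lambda,s}$, then by \eqref{endpoint} one weight equals $1$. The corresponding translation matches two copies of the same patch, and this proves (a).

For (b), take the $\bn$ whose weight $\theta$ at $\tau$ is non-zero, and put $\tilde\tau=\tau+L_\lambda(\bn_s-\bn)$. If there is no such $\bn$, put $\theta=0$ and $\tilde\tau=\tau$. Passing from $\tau$ to $\tau+h$ changes each weight by $O(|h|\beta^{-\lambda})$. Finally, if $\bn'\in\Z^k$ and $(\bn')^\circ=O(1)$, then for $0\le j<k$ the number $\beta^{j-\lambda'}L_\lambda(\bn')$ is within $O(\vartheta^{\lambda-\lambda'})$ of the integer $L_{\lambda-\lambda'+j}(\bn')$.
\end{proof}

We may assume that $H$ is large, since otherwise Proposition~\ref{main} is trivial. From now on let
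\[
F(\tau)=H\int_0^{1/H}f(\floor{\tau+t})\,dt .
\]
Then $\Lip F\le2H$, and $F(\tau)=f(\floor\tau)$ unless $\{\tau\}>1-1/H$. The function $F$ is determined at level $\lambda$ as soon as $\beta^\lambda\ge H+2$.

The functions
\[
\chi^{\lambda,s}(\tau)=\frac{\dist(\tau,\R\setminus\Omega_{\lambda,s})}{\sum_{s'}\dist(\tau,\R\setminus\Omega_{\lambda,s'})}
\]
form a partition of unity. They have Lipschitz constant $O(\beta^{-\lambda})$, and they are determined at every level exceeding $\lambda$ by a large constant.

Let $\lambda_0<\dots<\lambda_n$ have large gaps, with $\beta^{\lambda_0}\ge H+2$. By Lemma~\ref{torus}(a) we have $F=\sum_s\chi^{\lambda_0,s}\cdot F_{\lambda_0,s}\circ\pi_{\lambda_0}$. We expand $\chi^{\lambda_0,s}$ at level $\lambda_1$ in the same way, and continue. On any interval of length $c_0\beta^{\lambda_n}/2$ this gives
\begin{equation}\label{product}
F(\tau)=\sum_{s_0,\dots,s_{n-1}}F_{\lambda_0,s_0}(\pi_{\lambda_0}(\tau))\prod_{l=1}^n\bigl(\chi^{\lambda_{l-1},s_{l-1}}\bigr)_{\lambda_l,s_l}(\pi_{\lambda_l}(\tau)),
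\end{equation}
where $s_n$ depends only on the interval. For $l\ge1$, the factor of level $\lambda_l$ has Lipschitz constant $O(\beta^{\lambda_l-\lambda_{l-1}})$ on $\T^k$.

\subsection{Exponential sums}
We prove (I) and (II) together. In (I) the index $i$ takes only the value $1$, and $\bfm=m_1=M=m$ is fixed. In (II) we have $i\in\{1,2\}$, and $\bfm=(m_1,m_2)$ is averaged over $m_1,m_2\sim M$. In both parts $x=MN$ and $N\ge x^{1/2}$.

Let $d=\lceil4c\rceil$. Put $d_0=d$ in case (A) and $d_0=c$ in case (B). Let $E$ be a large integer, and put $E_t=(2d+1-2t)E$. Let $V=\beta^v$ be the largest power of $\beta$ with $V^{E_0}\le x^c$, and put $Y=NV^{-2E}$. Then $Y\ge x^{1/4}$. For $n\sim N$ and $1\le y\le Y$ define
\[
g_i(n)=n_0+g(m_in),\qquad A_{i,t}=A_{i,t}(n,y)=\frac{g_i^{(t)}(n)}{t!}\,y^t .
\]
We have $A_{i,t}\ll x^c(Y/N)^t\asymp V^{E_t}$ for $1\le t\le d+1$. In case (B) the $A_{i,t}$ are integers, and they vanish for $t>d_0$.

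The constants are chosen in the following order. First come $\delta_1$ and $C_1$ below, which depend only on $d$ and $k$. Then $E$ is taken large, so that $V$ is as small a power of $x$ as we need. Next $\kappa$ is taken small, and a $(d,\kappa)$-scheme with $\eta\le1/2$ is fixed. Finally $\delta$ is taken small.

A quantity that depends on $\bfm$ is \emph{negligible} if the mean of its modulus is $O(x^{-2\delta})$. By Markov's inequality, it is then $O(1/H)$ outside a proportion $O(x^{-\delta})$ of the $\bfm$. In (I) there are no exceptions.

Put $\langle\xi\rangle=|\xi|$ in case (A) and $\langle\xi\rangle=\norm\xi$ in case (B).

\begin{lemma}\label{expsum}
\textup{(i)} There is $0<\delta_1<1$ with the following property. Let $1\le t\le d_0$ and $|\xi_i|\le V$. Suppose that, for some $i$, we have $\langle q\xi_i\rangle\ge V^{1/2-E_t}$ for all integers $1\le q\le V^{1/(2k)}$. Then
\[
\E_{\bfm,n}\sup_P\Bigl|\E_y\e\Bigl(\sum_i\xi_iA_{i,t}+P(y)\Bigr)\Bigr|\ll V^{-\delta_1},
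\]
where $P$ ranges over the real polynomials of degree at most $d$ without a term $y^t$.

\textup{(ii)} Let $C_1\ge1$, and let $E$ be large in terms of $C_1$. Suppose that all $|\xi_{i,t}|\le V^{C_1}$, and that $\langle q\xi_{1,0}\rangle\ge q^{-k}V^{-C_1}$ for all integers $1\le q\le V^{\sqrt E}$. Then
\[
\E_{\bfm}\Bigl|\E_{n,y}\e\Bigl(\sum_i\sum_{t=0}^{d_0}\xi_{i,t}A_{i,t}\Bigr)\Bigr|\ll V^{-2C_1}.
\]
\end{lemma}

\begin{proof}
In (II), by monotonicity in the variable with the larger coefficient, we have
\begin{equation}\label{nocancel}
\Bigl|\sum_i\xi_im_i^c\Bigr|\ge\gamma M^c\max_i|\xi_i|
\end{equation}
outside a proportion $O(\gamma+1/M)$ of the $\bfm$. In (I) this inequality is trivial for $\gamma\le1$.

(i) Put $\rho=V^{-\delta_1}$, and suppose that the mean exceeds $2\rho$. In what follows, exponents $O(1)$ depend only on $d$. By (S3) in $y$ and the pigeonhole principle, there is a fixed $q\le\rho^{-O(1)}$ such that
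\begin{equation}\label{major}
\Bigl\lVert q\sum_i\xi_i\,g_i^{(t)}(n)/t!\Bigr\rVert\le\rho^{-O(1)}Y^{-t}
\end{equation}
for a proportion at least $\rho^{O(1)}$ of the pairs $(\bfm,n)$.

In case (A) the expression in \eqref{major} is $\theta n^{c-t}$, where $\theta=q\binom ct\sum_i\xi_im_i^c$. Apply \eqref{nocancel} with $\gamma=V^{-1/4}$. Outside a proportion $O(V^{-1/4})$ of the $\bfm$ it gives
\[
V^{1/4}Y^{-t}\ll|\theta|N^{c-t}\le N^{2c+1}.
\]
By (S2), the proportion of pairs satisfying \eqref{major} is $\ll\rho^{-O(1)}V^{-1/4}$. This is a contradiction if $\delta_1$ is small.

In case (B) the expression is a polynomial in $n$ of degree at most $c-t$. Its coefficient of $n^{c-t}$ is a fixed non-zero integer times $q\sum_i\xi_im_i^c$. We apply the second part of (S3) in $n$. In (II) we then pigeonhole the denominator and the other $m$-variable, and apply it again in $m_i$. In (I) we use $m\le1/\rho$ and absorb $m^c$ into the denominator. Either way we find $1\le q'\le\rho^{-O(1)}$ with
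\[
\norm{q'\xi_i}\le\rho^{-O(1)}Y^{-t}N^{t-c}M^{-c}\ll\rho^{-O(1)}V^{-E_t}.
\]
For small $\delta_1$ this contradicts the hypothesis.

(ii) In case (A), apply \eqref{nocancel} with $\gamma=V^{-2C_1}$. For the non-exceptional $\bfm$, the terms with $t=0$ add up to a constant plus a multiple of $n^c$ of size at least $V^{-3C_1}x^c$. The other terms are multiples of $n^{c-t}$ of size $O(V^{C_1-2E}x^c)$. So the first dominates in every derivative. For each $y$, (S1) gives the bound $N^{-\alpha}\le V^{-2C_1}$.

In case (B), the coefficient of $n^c$ in the phase is a fixed non-zero integer times $\sum_i\xi_{i,0}m_i^c$. Suppose that the bound fails. We apply the first part of (S3) in $n$, and then treat $m_1$ as in (i). This gives $1\le q\le V^{O(C_1)}$ with $\norm{q\xi_{1,0}}\le V^{O(C_1)}x^{-c}$, which is impossible for large $E$.
\end{proof}

A character of $\T^k$, composed with $\pi_\lambda$, has the form $\tau\mapsto\e(\zeta\tau)$. Its \emph{frequency} is $\zeta=\beta^{-\lambda}\sum_{j<k}n_j\beta^j$, with integers $n_j$. We call $\zeta$ \emph{trivial} if $\langle\zeta\rangle=0$. If $\zeta$ is non-trivial, $|n_j|\le D$ and $\beta^\lambda\le D$, then
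\begin{equation}\label{liouville}
\langle q\zeta\rangle\gg(qD^2)^{-k}\qquad(q\ge1).
\end{equation}
In case (A) this follows by taking the norm of $\beta^\lambda\zeta$. In case (B), $\beta$ is a unit, so $\zeta\in\Z[\beta]\setminus\Z$. Then $q\zeta$ minus its nearest integer is a non-zero algebraic integer with conjugates $O(qD^2)$, and we take its norm.

\subsection{A weight on the shifts}
Let $\varphi$ be a smooth function supported in $[-1,1]^k$, with $\varphi\ge0$, $\widehat\varphi\ge0$ and $\varphi(0)=1$. For $l\le R$, let $\varphi_l$ be the periodization of $\varphi(V^{\epsilon_l}\bx)$. Its Fourier coefficients are non-negative and add up to $1$. The constant coefficient is $\gg V^{-k\epsilon_l}$. The coefficients of index larger than $V^{2\kappa}$ add up to less than any fixed power of $1/x$.

Consider
\[
\nu_0(n,y)=\prod_i\prod_{t=1}^{d_0}\prod_{b=3}^{E_t-1}\prod_{l=1}^R\varphi_l\bigl(\pi_0(\gamma_lV^{-b}A_{i,t})\bigr).
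\]
On its support, the conditions \eqref{cond} hold for all the numbers $A=V^{-b}A_{i,t}$ that occur in the product.

Truncate the Fourier series at $V^{2\kappa}$, multiply out, and collect equal frequencies. By positivity, the constant term is $\gg V^{-2dE_0k\kappa}$. Let $\nu$ be $\nu_0$ divided by this constant term. For small $\kappa$ we obtain
\begin{equation}\label{nu}
\nu(n,y)=1+\sum_{\xi\ne0}c(\xi)\e\Bigl(\sum_i\sum_{t=1}^{d_0}\xi_{i,t}A_{i,t}\Bigr)+O(1/x),\qquad\sum_\xi|c(\xi)|\le V^{\delta_1/2}.
\end{equation}

Here $|\xi_{i,t}|\ll V^{3\kappa-2}$. Moreover $V^{E_t-1}\xi_{i,t}$ lies in $\Z[\beta]$, and its other conjugates are $O(V^{3\kappa})$ because $\beta$ is a Pisot number. Taking norms, we find for small $\kappa$ that
\begin{equation}\label{xi}
\xi_{i,t}=0\qquad\text{or}\qquad V^{1/2-E_t}\le|\xi_{i,t}|\le V^{-3/2}.
\end{equation}
So every non-zero $\xi_{i,t}$ satisfies the hypothesis of Lemma~\ref{expsum}(i).

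For integers $z$ with $|z|\le V^{2\kappa}$, and $0\le t\le d$, Taylor's formula gives
\begin{equation}\label{taylor}
A_{i,t}(n+yz,y)=\sum_{t'=t}^d\binom{t'}tz^{t'-t}A_{i,t'}(n,y)+O(V^{1-E}).
\end{equation}
Insert this into \eqref{nu}. For $\xi\ne0$, let $t$ be minimal such that some $\xi_{i,t}\ne0$. The term of degree $t$ in $y$ of the new phase is still $\sum_i\xi_{i,t}A_{i,t}(n,y)$. Hence, by Lemma~\ref{expsum}(i),
\begin{equation}\label{marginal}
\E_n\bigl|\E_y\nu(n-yz,y)-1\bigr|\quad\text{is negligible, uniformly in }z.
\end{equation}
In particular we may discard the $\bfm$ for which $\E_{n,y}\nu>2$.

Let $\Phi(n)=F(g_1(n))$ in (I), and $\Phi(n)=F(g_1(n))\overline{F(g_2(n))}$ in (II). The sum to be estimated equals $\sum_{n\in I}\Phi(n)+O(N/H)$. This follows from (S2) in case (A), and there is no error in case (B).

For $r\in[H]^J$ put
\[
z(r)=r_1Q_1+\dots+r_JQ_J\le V^{2\kappa}.
\]
By \eqref{marginal} we may insert the factor $\E_r\E_y\nu(n-yz(r),y)$ into the sum over $n$. We then replace $n$ by $n+yz(r)$. The ends of $I$ cause an error $O(YV^2)=O(NV^{2-2E})$. Up to a negligible term that does not depend on $I$, we get
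\begin{equation}\label{shifted}
\frac1N\Bigl|\sum_{n\in I}\Phi(n)\Bigr|\ll\E_{n,y}\,\nu(n,y)\bigl|\E_r\Phi(n+yz(r))\bigr|.
\end{equation}

\subsection{Removing the digits}
By \eqref{taylor}, we may replace $g_i(n+yz(r))$ in \eqref{shifted} by
\[
\tau_i(r)=\sum_{t=0}^{d_0}A_{i,t}z(r)^t .
\]
All these numbers are $n_0+O(V^{E_0})$. We apply \eqref{product} with levels running from $2v$ to $(E_0+1)v$. For $1\le t\le d$ we let $(E_t-1)v$ and $(E_t+1)v$ be consecutive levels. All other gaps are chosen between $\eta v/8$ and $\eta v/4$, and we call them \emph{short}. The numbers of levels and of terms in \eqref{product} are then $O(1)$.

Let $\lambda$ be the upper end of a short gap. Then $\lambda=bv-u$ with $0\le u<v$ and $b\ge3$. For each $1\le t\le d_0$ we have $b\le E_t-1$ or $b\ge E_t+2$. Suppose that $\nu(n,y)\ne0$, and let $Q$ be a product of at most $d$ multipliers including $Q_{j(u)}$. Then
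\[
\norm{\beta^{-\lambda}QA_{i,t}}_*\le V^{-\eta}\qquad(1\le t\le d_0).
\]
For $b\le E_t-1$ this is \eqref{concl}. For $b\ge E_t+2$ the number $\beta^{-\lambda}QA_{i,t}$ is itself $O(V^{d\kappa-1})$.

Now expand $z(r)^t$. We see that replacing $r_{j(u)}$ by $0$ moves $\pi_\lambda(\tau_i(r))$ by $O(H^dV^{-\eta})$. The factor of level $\lambda$ has Lipschitz constant $O(V^{\eta/4})$. Up to an error $O(V^{-\eta/2})$, it is therefore independent of $r_{j(u)}$.

So on the support of $\nu$, and up to a negligible error, $\Phi(n+yz(r))$ is a sum of $O(1)$ terms $\Psi(r)W(r)$. Here $W$ is a cylinder product, and $\Psi$ is the product of the factors of the levels $bv$ with
\[
b\in\mathcal B=\{2,E_1+1,\dots,E_d+1\}.
\]
We apply (S5) and H\"older's inequality to \eqref{shifted}. The $2^J$-th power of its right side is then bounded, up to a constant factor and a negligible term, by a sum of $O(1)$ averages $\E_{r^0,r^1}|\Sigma|$, where
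\[
\Sigma=\E_{n,y}\,\nu(n,y)\prod_{\omega\in\{0,1\}^J}\mathcal C^{|\omega|}\Psi(r^\omega).
\]

Write $z_\omega=z(r^\omega)$ and $\tau_\omega=\tau_1(r^\omega)$. The multipliers are non-zero. Hence, outside a proportion $O(1/H)$ of the pairs $(r^0,r^1)$, we have $z_\omega\ne z_0$ for all $\omega\ne0$. Put $K=2^J$. It now suffices to prove, uniformly for such pairs, that
\begin{equation}\label{goal}
\Sigma\ll\U_K(f;H)+1/H+(\text{negligible}).
\end{equation}

\subsection{The lowest digits}
We prove \eqref{goal} in four steps.

\smallskip
\emph{Step 1: an additional shift.} The product over $\omega$ is a function of the points $\pi_{bv}(A_{i,t})$, $b\in\mathcal B$, with Lipschitz constant at most $V^4$. The number of these points is bounded in terms of $d$. By (S4) we may replace this function by a trigonometric polynomial of degree and weight at most $V^C$, where $C\ge2$ depends only on $d$ and $k$.

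Let $h\in\Z$. Replace the single argument $\pi_{2v}(A_{1,0})$ by $\pi_{2v}(A_{1,0}+h)$. This changes only those terms in which that argument has a non-trivial frequency $\zeta$. Multiply such a term by a term of \eqref{nu}. The total frequency of $A_{1,0}$ is then $\zeta+O(V^{C-E})$. By \eqref{liouville}, Lemma~\ref{expsum}(ii) applies with $C_1=2kC+1$. So these terms contribute $O(V^{C+1-2C_1})$ on average over $\bfm$, which is negligible.

We may therefore average over $h\in[H]$. Bounding the factors that do not involve $h$ by $1$, we obtain, for some chart $s$,
\begin{equation}\label{step1}
|\Sigma|\le\E_{n,y}\,\nu(n,y)\Bigl|\E_{h\in[H]}\prod_\omega\mathcal C^{|\omega|}F_{2v,s}\bigl(\pi_{2v}(\tau_\omega+h)\bigr)\Bigr|+(\text{negligible}).
\end{equation}

\smallskip
\emph{Step 2: lowering the level.} Let $\lambda$ be minimal with $\beta^\lambda\ge H^2$. Lemma~\ref{torus}(b) at level $2v$, applied to $\tau_\omega$, gives $\theta_\omega$ and $\tilde\tau_\omega$. The interval $[\tilde\tau_\omega,\tilde\tau_\omega+H]$ lies in some $\Omega_{\lambda,s_\omega}$. We use Lemma~\ref{torus}(a) at level $\lambda$, together with $\Lip F_{\lambda,s_\omega}\ll H^3$ and $\vartheta^{2v-\lambda}\le H^{-4}$. This gives
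\[
F_{2v,s}\bigl(\pi_{2v}(\tau_\omega+h)\bigr)=\theta_\omega F_{\lambda,s_\omega}\bigl(\pi_\lambda(\tau_\omega+h)\bigr)+O(1/H)\qquad(h\in[H]).
\]
So the modulus in \eqref{step1} is at most $\Theta(\pi_\lambda(A_{1,0}),\dots,\pi_\lambda(A_{1,d_0}))+O(1/H)$, where
\[
\Theta(\bx_0,\dots,\bx_{d_0})=\sum_{(s_\omega)}\Bigl|\E_{h\in[H]}\prod_\omega\mathcal C^{|\omega|}F_{\lambda,s_\omega}\Bigl(\pi_\lambda(h)+\sum_{t=0}^{d_0}z_\omega^t\bx_t\Bigr)\Bigr|.
\]
The sum runs over all $O(1)$ families of charts.

\smallskip
\emph{Step 3: equidistribution.} The function $\Theta$ depends only on the $2^J$ points $\sum_tz_\omega^t\bx_t$, and it has Lipschitz constant $O(H^3)$ in these points. By (S4), it is within $O(1/H)$ of a trigonometric polynomial in the $\bx_t$ of weight $H^{O(1)}\le V^{\delta_1/4}$ and degree at most $V^{3d\kappa}$.

Take a term of this polynomial, with frequencies $\zeta_0,\dots,\zeta_{d_0}$, and multiply it by the term of \eqref{nu} with frequency vector $\xi$. There is cancellation in the following three cases.
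\begin{itemize}
\item Some $\zeta_t$ with $t\ge1$ is non-trivial. Then \eqref{liouville} and \eqref{xi} give $\langle q(\zeta_t+\xi_{1,t})\rangle\ge V^{-1}$ for $q\le V^{1/(2k)}$, and Lemma~\ref{expsum}(i) applies.
\item All $\zeta_t$ with $t\ge1$ are trivial, and $\xi\ne0$. Trivial frequencies can be dropped from the phase, and Lemma~\ref{expsum}(i) applies by \eqref{xi}.
\item We have $\xi=0$, and only $\zeta_0$ is non-trivial. Then Lemma~\ref{expsum}(ii) applies.
\end{itemize}
The total contribution of these cases is negligible.

The remaining terms add up to $\int_{\Gamma^{d_0+1}}\Theta+O(1/H)$, where $\Gamma\subseteq\T^k$ is the annihilator of the trivial frequencies. This group contains $\pi_\lambda(1)$. It equals $\T^k$ in case (A). In case (B) its dual group is $\Z[\beta]/\Z$, which is torsion-free. So $\Gamma$ is a torus in both cases.

\smallskip
\emph{Step 4: the integral.} Since $\Gamma$ is divisible, for each $\omega\ne0$ there is $\mathbf y_\omega\in\Gamma$ with $(z_\omega-z_0)\mathbf y_\omega=\pi_\lambda(1)$. The integral does not change under the substitution
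\[
(\bx_0,\bx_1)\mapsto(\bx_0,\bx_1)+\sum_{\omega\ne0}h_\omega\,(z_\omega\mathbf y_\omega,-\mathbf y_\omega).
\]
We average over all $h_\omega\in[H]$, and fix the points $\bx_t$ and the charts.

For $\omega\ne0$, the factor with index $\omega$ does not depend on $h_\omega$. Taking the modulus amounts to multiplying by a number of modulus $1$ that does not depend on $h$. Together these form a cylinder product in the $K$ variables $h$ and $h_\omega$.

The factor with index $0$ equals $F_{\lambda,s_0}(\bx+\pi_\lambda(h+\sum_\omega h_\omega))$ for some fixed $\bx\in\T^k$. The set $\pi_\lambda(\R)$ is dense in $\T^k$. So by Lemma~\ref{torus}(b) this factor is
\[
\theta F\Bigl(\tilde\tau+h+\sum_{\omega\ne0}h_\omega\Bigr)+O(1/H)
\]
for some $\theta\in[0,1]$ and some real $\tilde\tau$. On the integers, $F(\tilde\tau+\cdot)$ is a convex combination of two translates of $f$. Hence
\[
\int_{\Gamma^{d_0+1}}\Theta\ll\U_K(f;H)+1/H .
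\]
This proves \eqref{goal}. Taking $\delta\le2^{-J}$ completes the proof of Proposition~\ref{main}. \qed

\end{document}
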